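\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\va}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vk}{\varkappa}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\nb}{\bar{\mathsf{n}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
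\title{Quantitative unique continuation in stochastic homogenization of parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study unique continuation for second order parabolic equations with bounded measurable, rapidly oscillating random coefficients, which may depend on time. Observability and propagation of smallness are shown to hold uniformly in $\va$, up to the remainders $\exp(-cT\va^{-2}|\log\va|^{-C})$ and $\exp(-c\va^{-1}|\log\va|^{-C})$ respectively. For smooth isotropic time independent media the first remainder is removed, which gives almost sure uniform null controllability in every dimension $d\ge2$. The proof uses a Carleman estimate, obtained from concentration of a Hermitized resolvent rather than from corrector expansions.
\end{abstract}

\section{Introduction}
Let $\Om\subset\R^d$, $d\ge2$, be a bounded domain. We are interested in unique continuation, uniformly in $\va$, for the initial-Dirichlet problem
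\begin{equation}\label{eq1}
\begin{cases}
\pa_tu_\va+\mc L_\va u_\va=0 &\text{in }\Om\times(0,T),\\
u_\va=0&\text{on }\pa\Om\times(0,T),\\
u_\va=u^0\in L^2(\Om)&\text{on }\Om\times\{t=0\},
\end{cases}
\end{equation}
where $\mc L_\va=-\dv\big(A(x/\va,t/\va^2)\na\big)$. The real matrix $A$ is measurable, not necessarily symmetric, and satisfies, for some $\mu>0$,
\begin{equation}\label{cod1}
A\xi\cdot\xi\ge\mu|\xi|^2\quad\text{for }\xi\in\R^d,\qquad |A|\le1/\mu .
\end{equation}
It is a random field on $\R^D$, where either $D=d+1$ (the \emph{time dependent case}) or $D=d$ (the \emph{time independent case}). We assume that it is a local function of a marked Poisson process $\Xi$ of constant intensity on $\R^D\times[0,1]$:
\begin{equation}\label{cod2}
A(Y)=\mc F\big((\Xi-Y)\cap(B_1\times[0,1])\big),\qquad Y\in\R^D,
\end{equation}
with $\mc F$ an arbitrary measurable map. Media with Poisson inclusions are the basic example. The ellipticity ratio is arbitrary.

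As $\va\to0$, $u_\va$ converges to the solution of an equation with constant coefficients, at a rate which is a power of $\va$. The limit equation has the unique continuation property. The oscillating one may fail to have it, and a convergence rate transfers the property only up to an algebraic error. We show that the true error is exponentially small. Set
\begin{equation}\label{lam}
\la_\va=\va^{-1}|\log\va|^{-N},
\end{equation}
where $N$ depends only on $d$ and $\mu$. The first result is an observability inequality.

\begin{theorem}\label{t1}
Let $\Om$ be a bounded $C^2$ domain and $\om\subset\Om$ a nonempty open set. Assume that $A$, time dependent or not, satisfies \eqref{cod1} and \eqref{cod2}. There is a random variable $\va_*\in(0,1/2]$ with
\begin{equation}\label{tail}
\PP(\va_*<\va)\le C\exp(-|\log\va|^2),\qquad 0<\va<1,
\end{equation}
such that for $\va\le\va_*$ and $C/\la_\va\le T\le1$, every weak solution of \eqref{eq1} satisfies
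\begin{equation}\label{t1re}
\|u_\va(T)\|_{L^2(\Om)}\le e^{C/T}\|u_\va\|_{L^2(\om\times(0,T))}+e^{-cT\la_\va^2}\|u^0\|_{L^2(\Om)} .
\end{equation}
The constants $C,c>0$ depend only on $d,\mu,\Om,\om$ and the law of $A$.
\end{theorem}

For time independent coefficients and $d\ge3$, the remainder in \eqref{t1re} is optimal up to the logarithm in \eqref{lam}; see Remark \ref{r1}. The second result concerns solutions without boundary conditions.

\begin{theorem}\label{t2}
Under the assumptions of Theorem \ref{t1}, let $\Om'\Subset\Om$ and $\va\le\va_*$. If $A$ is time dependent and $u\in L^2(0,1;H^1(\Om))$ solves $\pa_tu+\mc L_\va u=0$, then
\begin{equation}\label{t2re1}
\|u\|_{L^2(\Om'\times(\frac14,\frac34))}\le C\|u\|^\theta_{L^2(\om\times(0,1))}\|u\|^{1-\theta}_{L^2(\Om\times(0,1))}+Ce^{-c\la_\va}\|u\|_{L^2(\Om\times(0,1))}.
\end{equation}
If $A$ is time independent and $u\in H^1(\Om)$ solves $\mc L_\va u=0$, then
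\begin{equation}\label{t2re2}
\|u\|_{L^2(\Om')}\le C\|u\|^\theta_{L^2(\om)}\|u\|^{1-\theta}_{L^2(\Om)}+Ce^{-c\la_\va}\|u\|_{L^2(\Om)} .
\end{equation}
Here $\theta\in(0,1)$, $C$ and $c$ depend also on $\Om'$.
\end{theorem}

In smooth isotropic media no remainder is needed in \eqref{t1re}.

\begin{theorem}\label{t3}
Under the assumptions of Theorem \ref{t1}, suppose that $A=\mathsf a(y)I$ is time independent and $|\na\mathsf a|+|\na^2\mathsf a|\le1/\mu$. For $0<T\le1$ there is a nonrandom $\va_T>0$ such that, for $\va\le\min\{\va_*,\va_T\}$, every weak solution of \eqref{eq1} satisfies
\begin{equation}\label{t3re}
\|u_\va(T)\|_{L^2(\Om)}\le e^{C/T}\|u_\va\|_{L^2(\om\times(0,T))}.
\end{equation}
Almost surely, $\pa_t+\mc L_\va$ is null controllable from $\om$ in time $T$, with a cost that is bounded uniformly in $\va\in(0,1]$.
\end{theorem}

The three theorems come from a Carleman estimate that holds for all values of the large parameter $\la$ up to $\la_\va$. The following heuristic shows why this range is not perturbative. A Carleman estimate for the homogenized operator tolerates a relative error of size $\la^{-1/2}$. On the other hand, a time independent random medium fluctuates by $(\va\la)^{d/2}$ at the wavelength $1/\la$, and no deterministic effective operator removes this error. A comparison in norm therefore stops at $\la\approx\va^{-d/(d+1)}$.

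To go further we use that the characteristic set of the conjugated operator has codimension two. The inverse square of the symbol then diverges only logarithmically, so the disorder scatters very little into this set. In Section 2 we introduce the conjugated operators on a large torus and record what is needed from qualitative homogenization. Section 3 is the core of the paper. There we show that the Hermitized resolvent is close to its expectation in operator norm, even when the spectral parameter is much smaller than the disorder. We also show that the expectation has an effective symbol $\hh$ which is $C^1$ close to the homogenized one. We never compute $\hh$. These facts give an estimate for a pair of linear weights, Theorem \ref{t3.1}. In Section 4 we sum it to a Carleman estimate and treat time dependent coefficients. Time independent coefficients are treated in Section 5.

We end the introduction with earlier work. For periodic parabolic systems the sharp $O(\va)$ rate is due to Geng and Shen \cite{gs} in the second order case, and to Niu and Xu \cite{nx} in the higher order case. For random coefficients, algebraic rates and large-scale regularity of every finite order were obtained in \cite{abm}; see \cite{akm} for the elliptic theory.

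Unique continuation in periodic homogenization was first studied by Lin and Shen \cite{ls}. Three-ball inequalities with an algebraic remainder were proved in \cite{kz}, and parabolic and Carleman-type versions in \cite{z1,z2}. Armstrong, Kuusi and Smart \cite{aks1,aks2} reached the optimal, exponential range for periodic elliptic equations. Their proof relies on periodic correctors of all orders, which are not available in random media. Estimate \eqref{t2re2} is the random counterpart of their three-ball inequality, with a logarithmic loss and an unspecified exponent $\theta$.

Uniform null controllability in homogenization goes back to L\'opez and Zuazua \cite{lz}, who treated periodic media in dimension one. In that dimension periodicity is not needed \cite{ae,bt}. In higher dimensions, Tebou \cite{te} obtained a result for periodic densities with the help of an additional vanishing control. We know of no earlier estimate of the form \eqref{t1re}--\eqref{t3re} for random coefficients in dimension $d\ge2$. Unlike \cite{nx}, we treat only scalar second order equations, because Lemma \ref{l2.3} needs simple characteristics.

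Several tools are borrowed. Hermitization is due to Girko \cite{gi}, and the induction on the spectral parameter follows the proofs of local laws for random matrices \cite{ey}. Matrix concentration was applied to the Anderson model by Black, Drogin and Hern\'andez \cite{bdh}. Combining a variance inequality with the Meyers estimate is an idea of Naddaf and Spencer \cite{ns}, and the inverse of an averaged resolvent was studied by Bourgain \cite{bo}. The size of the same characteristic set is exploited in the Calder\'on problem \cite{ht,cr}. The passage from Carleman estimates to observability follows \cite{fi,lr,mi}.

\section{Qualitative homogenization}

\subsection{Conjugated operators on a torus}
We write $X=(x,t)$ in the time dependent case and $X=x$ otherwise. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm, and functions may be complex valued.

Fix $0<\ell\le1$, an integer $L\ge10$ and an orthonormal system of space coordinates. The field $A_\ell(X)=A(x/\ell,t/\ell^2)$ is generated by a rescaled copy of $\Xi$. Restrict this copy to $[-L/2,L/2)^D$, extend it periodically, and apply \eqref{cod2}. The result is a random matrix $a$ on $\T=\R^D/L\mathbb Z^D$. Its law is invariant under all translations of $\T$, and $a=A_\ell$ on $[-L/2+1,L/2-1]^D$. All estimates below are uniform in the choice of coordinates.

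Divide $\T$ into congruent cubes $Q$ with side in $[\ell,2\ell]$. The restrictions of the process to these cubes are independent. Replacing the restriction to $Q$ by an independent copy changes $a$ only in $3Q$. A superscript $Q$ marks the resampled objects, and $\E'$ is the expectation over the copies. The letter $U$ stands for the unit cubes of the integer grid. For an operator $S$ with values in $L^2(\T)$ or $L^2(\T;\C^2)$ we put
$$[S]=\max_U\|1_US\|.$$

In the time dependent case let $P=\pa_t-\dv(a\na)$ and $z=(\zeta,\varpi)\in\C^{d+1}$. In the time independent case let $P=E-\dv(a\na)$ and $z=\zeta\in\C^d$. Here $E\in\C$ is a fixed parameter with $|E|\le c_0$, and $c_0=c_0(d,\mu)$ is a small constant. Define
$$P(z)=e^{-iz\cdot X}Pe^{iz\cdot X},\qquad\na_z=\na+i\zeta .$$
If $\Lambda=\Lambda(d,\mu)$ is large, then $\Lambda+P(z)$ is coercive for $|\im z|<4$. Set
$$B(z)=(\Lambda+P(z))^{-1},\qquad H(z)=B(z)P(z)=1-\Lambda B(z).$$
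These operators are holomorphic in $z$, and the energy estimate gives
\begin{equation}\label{en}
\|B\|+\|\na_zB\|+\|\na_{\bar z}B^*\|\le C .
\end{equation}
By Cauchy's inequality, $\|\pa_zH\|\le C$ for $|\im z|\le3$. The letter $k$ denotes frequencies in $\frac{2\pi}L\mathbb Z^D$. Since
\begin{equation}\label{cov}
B(z+k)=e^{-ik\cdot X}B(z)e^{ik\cdot X},
\end{equation}
we may assume $|\re z|\le D$ when estimating operators.

\begin{lemma}\label{l2.1}
Let $|\im z|<4$ and $|\re z|\le D$. The following estimates hold for every bounded operator $S$, and also with $(B^*,\na_{\bar z})$ in place of $(B,\na_z)$.

{\rm(i)} There is $\alpha=\alpha(d,\mu)>0$ such that $\|1_{3Q}\na_zBS\|\le C\ell^\alpha[S]$.

{\rm(ii)} For each $\eta>0$ there are nonrandom orthogonal projections $\Pi_U$ in $L^2(U)$, of rank at most $C(\eta)$, such that $\|(1-\Pi_U)1_UBS\|\le\eta[S]$.

{\rm(iii)} If $\Pi^K$ is the Fourier projection on $\{|k|\le K\}$, $K\ge1$, then $\|(1-\Pi^K)B\|\le CK^{-1/2}$.
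\end{lemma}
\begin{proof}
Let $v=Bf$. The energy estimate with the weight $e^{-c\dist(\cdot,U)}$ gives
$$\|v\|_{L^2(3U)}+\|\na v\|_{L^2(3U)}\le C\sum_{U'}e^{-c\dist(U,U')}\|f\|_{L^2(U')}.$$
If $f=Sf_0$ and $\|f_0\|\le1$, the right side is at most $C[S]$. We have $Pv=f_1+\dv F_1$ with $|f_1|\le|f|+C|v|+C|\na v|$ and $|F_1|\le C|v|$. Subtracting a solution of the heat or Laplace equation with source $f_1$ leaves only data in divergence form. By the Sobolev embedding these data lie in $L^{p}$ for some $p>2$. The Meyers estimate \cite{me,gst} now yields $\|v\|_{L^p(U)}+\|\na v\|_{L^p(U)}\le C[S]$ for some $p=p(d,\mu)>2$. Then (i) follows from H\"older's inequality.

On $U$, the function $v$ is bounded in $L^2_tH^1_x\cap H^1_tH^{-1}_x$ by $C[S]$. In the time independent case the same is true in $H^1$. These spaces embed compactly in $L^2(U)$, which gives (ii). The corresponding bounds on $\T$ and Parseval's identity give (iii).
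\end{proof}

\subsection{Effective symbols}
We recall the qualitative homogenization theorem \cite{zko,jko}. There is a constant elliptic matrix $\bar A$, with bounds depending only on $d$ and $\mu$, for which the following holds almost surely. Suppose that $\ell_j\to0$, that $\pa_tv_j-\dv(A_{\ell_j}\na v_j)\to f$ in $L^2_{loc}$, and that $v_j\to v$ weakly in the local energy space. Then $\pa_tv-\dv(\bar A\na v)=f$. The same is true for elliptic equations. We replace $\bar A$ by its symmetric part, so that $\bar A\ge\mu$, and set
$$p(z)=E+\bar A\zeta\cdot\zeta,\qquad h_0(z)=\frac{p(z)}{\Lambda+p(z)},$$
where $E$ stands for $i\varpi$ in the time dependent case. We may assume that $\re(\Lambda+p)\ge1$ for $|\im z|<4$.

By stationarity and \eqref{cov}, $\E H(z)$ is a Fourier multiplier with a symbol of the form $k\mapsto h(z+k)$. The function $h$ is bounded and holomorphic. By Lemma \ref{l2.1}(iii),
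\begin{equation}\label{hinf}
|h(z)-1|\le C|\re z|^{-1/2}.
\end{equation}

\begin{lemma}\label{l2.2}
As $\ell\to0$ and $L\to\infty$, we have $h-h_0\to0$ in $C^1_{loc}(\{|\im z|<4\})$, uniformly in $E$ and in the choice of coordinates.
\end{lemma}
\begin{proof}
By holomorphy it is enough to prove pointwise convergence along sequences for which $E$ and the coordinates converge. Let $w=B(z)1$, so that $h(z)=1-\Lambda\,\E\int_Uw$. By the proof of Lemma \ref{l2.1}, $w$ is bounded in the energy space of each unit cube by a fixed constant, and is precompact in $L^2_{loc}$. On any compact set, $a$ eventually coincides with $A_\ell$. Hence every limit of $w$ is a tempered solution of the constant coefficient equation with symbol $\Lambda+p(z+\cdot)$ and right side $1$. The only such solution is $(\Lambda+p(z))^{-1}$. Dominated convergence finishes the proof.
\end{proof}

From now on $z$ belongs to the convex set
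$$\mc Z=\big\{z:\ \im\zeta=\eta e_1,\ \tfrac12\le\eta\le2,\ |\im\varpi|\le c_0\big\},$$
where the last condition is absent in the time independent case.

\begin{lemma}\label{l2.3}
There are $c_1,c_2\in(0,1/2)$ such that the following holds for small $\ell$ and large $L$. Let $\hh:\mc Z\to\C$ be any function with $\|\hh-h\|_{C^1(\mc Z)}\le c_1$.

{\rm(i)} For $z\in\mc Z$ and $1/L\le s\le c_2$, we have $\#\{k:|\hh(z+k)|\le s\}\le CL^Ds^2$.

{\rm(ii)} If $z,z'\in\mc Z$ differ only in $\zeta_1$, then $|\hh(z)|+|\hh(z')|\ge c_2\min\{1,|\zeta_1-\zeta_1'|\}$.
\end{lemma}
\begin{proof}
By \eqref{hinf}, $|\hh|\ge1/2$ outside a fixed compact convex set $\mc Z'\subset\mc Z$. By Lemma \ref{l2.2}, we may assume $\|\hh-h_0\|_{C^1}\le2c_1$ in a neighborhood of $\mc Z'$ in $\mc Z$.

With $\xi=\re\zeta$ we have
$$\re p=\bar A\xi\cdot\xi-\eta^2\bar A_{11}+\re E,\qquad \im p=2\eta\,\bar Ae_1\cdot\xi+\im E.$$
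Thus $|\xi|\ge c$ on $\{p=0\}$. We claim that on this set the differentials of $\re p$ and $\im p$ with respect to $\re z$ are linearly independent. In the time dependent case this is clear, since $\im E=\re\varpi$ is one of the variables. In the other case $|\bar Ae_1\cdot\xi|\le c_0$, so $\xi$ is not parallel to $e_1$ if $c_0$ is small. This proves the claim.

Hence, if $c_1$ and $c_2$ are small, the set $\{|\hh|\le2c_2\}$ is covered by a bounded number of boxes with the following property: in each of them, $\hh$ is uniformly bi-Lipschitz as a function of two of the coordinates of $\re z$. For fixed $\im z$, the set $\{|\hh|\le s\}$ therefore has measure at most $Cs^2$ when $s\le2c_2$. Since $\hh$ is Lipschitz, (i) follows by applying this with $s+C/L$ in place of $s$.

For (ii) we may assume $z,z'\in\mc Z'$. We have $p(z)-p(z')=(\zeta_1-\zeta_1')\big(\bar A_{11}(\zeta_1+\zeta_1')+b\big)$ with $b$ real. The second factor has imaginary part at least $\mu$. So $|h_0(z)-h_0(z')|\ge c|\zeta_1-\zeta_1'|$, and the same holds for $\hh$ with $c-2c_1$ in place of $c$.
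\end{proof}

\section{Averaged resolvents and auxiliary estimates}
We use three concentration inequalities for functions of independent variables. Let $Z$ be such a function, and assume that it is bounded. If $Z$ takes values in a Hilbert space, the Efron--Stein inequality reads
\begin{equation}\label{ES}
\E\|Z-\E Z\|^2\le\tfrac12\sum_Q\E\E'\|Z-Z^Q\|^2 .
\end{equation}
If $Z$ is real and $\sum_Q\E'(Z-Z^Q)_+^2\le v$ for a constant $v$, then by \eqref{ES} and \cite{blm},
\begin{equation}\label{BLM}
\operatorname{Var}Z\le v,\qquad\PP(Z>\E Z+s)\le e^{-s^2/4v}\quad\text{for }s>0 .
\end{equation}
If $Z$ is a Hermitian matrix and $V=\frac12\sum_Q\E'(Z-Z^Q)^2$, then by \cite{pmt}, for every integer $q\ge1$,
\begin{equation}\label{PMT}
\big(\E\tr(Z-\E Z)^{2q}\big)^{1/2q}\le2\sqrt q\,\big(\E\tr V^q\big)^{1/2q}.
\end{equation}

In Lemmas \ref{l3.1}--\ref{l3.4} we assume that $L$ is sufficiently large and that
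\begin{equation}\label{range}
\Theta=\log L,\qquad q=\lceil\Theta^2\rceil,\qquad\delta:=\ell^\alpha\le\Theta^{-3},\qquad 1/L\le\ga\le1 .
\end{equation}
For $z\in\mc Z$ define, on $L^2(\T;\C^2)$,
$$\mc H=\begin{pmatrix}0&H(z)\\H(z)^*&0\end{pmatrix},\qquad G=(\mc H-i\ga)^{-1},\qquad\nn=\nn(z,\ga)=[G].$$
Since $GG^*=G^*G=(\mc H^2+\ga^2)^{-1}$, we have $\nn=[G^*]$, $c\le\nn\le1/\ga$, and
\begin{equation}\label{mono}
\nn(z,\ga')\le2\nn(z,\ga)\quad\text{for }\ga/2\le\ga'\le\ga .
\end{equation}
Our first aim is to show that $\nn$ is at most of order $\nn_0=C_*\Theta^{1/2}$. The constant $C_*\ge1$ is fixed in Lemma \ref{l3.3}. The constants $C$ do not depend on $C_*$, but the threshold for $L$ does. Let
$$\nb=9\nn_0\ \text{ if }\nn\le8\nn_0,\qquad\nb=L\ \text{ otherwise}.$$

\begin{lemma}\label{l3.1}
We have
\begin{equation}\label{l31a}
\sum_Q\big(1/\nn^Q-1/\nn\big)_+^2\le C\delta^2 .
\end{equation}
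Moreover, for every $f$, and also with $G^*$ in place of $G$,
\begin{equation}\label{l31b}
\sum_Q\E'\|(G-G^Q)f\|^2\le C\delta^2\nb^2\|Gf\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mc E(f_1,f_2)=(\na_{\bar z}B^*f_1,\na_zBf_2)$. The resolvent identity gives
$$\langle(B-B^Q)f_2,f_1\rangle=\langle(a^Q-a)\na_zBf_2,\na_{\bar z}B^{Q*}f_1\rangle=\langle(a^Q-a)\na_zB^Qf_2,\na_{\bar z}B^{*}f_1\rangle .$$
Consequently $|\langle(\mc H^Q-\mc H)f,f'\rangle|\le C\|1_{3Q}\mc Ef\|\,\|1_{3Q}\mc E^Qf'\|$. We have $G-G^Q=G^Q(\mc H^Q-\mc H)G$, and $\|1_{3Q}\mc E^QG^{Q*}\|\le C\delta\nn^Q$ by Lemma \ref{l2.1}(i). Together with \eqref{en}, this yields
\begin{equation}\label{res}
\|(G-G^Q)f\|\le C\delta\,\nn^Q\|1_{3Q}\mc EGf\|,\qquad\sum_Q\|1_{3Q}\mc EGf\|^2\le C\|Gf\|^2 ,
\end{equation}
and the same for $G^*$.

If $\|f\|=1$ and $f$ is supported in some $U$, then $\nn^Q\ge\|G^{Q*}f\|$. Hence \eqref{res} implies
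$$\frac1{\nn^Q}-\frac1{\|G^*f\|}\le C\delta\,\frac{\|1_{3Q}\mc EG^*f\|}{\|G^*f\|}.$$
Take positive parts, square, and sum over $Q$. Letting $\|G^*f\|\to\nn$, we get \eqref{l31a}. By symmetry, $|1/\nn^Q-1/\nn|\le C\delta$. Since $\delta\nn_0$ is small, it follows that $\nn^Q\le\nb$ for every $Q$. Now \eqref{l31b} follows from \eqref{res}.
\end{proof}

We call $\ga$ \emph{good} if
\begin{equation}\label{good}
\PP\big(\nn(z,\ga)>8\nn_0\big)\le e^{-\Theta^4}\quad\text{for every }z\in\mc Z .
\end{equation}
For good $\ga$ we have $(\E\nb^{4q})^{1/4q}\le10\nn_0$.

The operator $\E G$ is a Fourier multiplier, with a $2\times2$ symbol of the form $k\mapsto g(z+k)$. Since $G=(\mc H+i\ga)(\mc H^2+\ga^2)^{-1}$, the diagonal entries of $g$ are purely imaginary, the other two are complex conjugates, and $\im g\ge c\ga$. So $g$ is invertible, and
\begin{equation}\label{M}
M:=g^{-1}=\begin{pmatrix}-i\ga_1&\hh\\ \bar\hh&-i\ga_2\end{pmatrix},\qquad g=\frac1{\ga_1\ga_2+|\hh|^2}\begin{pmatrix}i\ga_2&\hh\\ \bar\hh&i\ga_1\end{pmatrix},\qquad|M|\le CL .
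\end{equation}
Here $\ga_1,\ga_2>0$ and $\hh\in\C$ are nonrandom smooth functions of $z$, which depend on $\ga$.

\begin{lemma}\label{l3.2}
If $\ga$ is good, then $\ga\le\ga_1,\ga_2\le2\ga$ and $\|\hh-h\|_{C^1(\mc Z)}\le C\Theta^{-2}$.
\end{lemma}
\begin{proof}
Let $e,e'$ be constant $\C^2$-valued functions of norm one in $L^2(\T;\C^2)$. Set $w=GMe$ and $w'=G^*M^*e'$, where $M=M(z)$. Then $\E w=e$ and $\E w'=e'$. By \eqref{ES}, \eqref{l31b} and \eqref{good},
$$\E\|w-e\|^2\le C\delta^2\nn_0^2\,\E\|w\|^2+CL^6e^{-\Theta^4}.$$
We have $\E\|w\|^2=1+\E\|w-e\|^2$ and $\delta^2\nn_0^2\le C_*^2\Theta^{-5}$. The same reasoning applies to $w'$. Therefore
\begin{equation}\label{var}
\E\|w-e\|^2+\E\|w'-e'\|^2\le\Theta^{-4}.
\end{equation}

Pair the equation $(\mc H-i\ga)w=Me$ with $w$ and with $e'$, and take expectations:
$$\im\langle Me,e\rangle=-\ga\,\E\|w\|^2,\qquad\langle Me,e'\rangle=\E\langle(\mc H-i\ga)w,e'\rangle .$$
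By \eqref{var}, the first identity gives the bounds for $\ga_1,\ga_2$, and the second gives $|\hh-h|\le C\Theta^{-2}$. Finally, let $\pa$ be the derivative in any real coordinate of $\mc Z$. From $\pa M=-M(\pa g)M$ and $\pa G=-G(\pa\mc H)G$ we obtain
$$\langle(\pa M)e,e'\rangle=\E\langle(\pa\mc H)w,w'\rangle=\E\langle(\pa\mc H)e,e'\rangle+O(\Theta^{-2}),$$
by \eqref{var} and $\|\pa\mc H\|\le C$. Thus $|\pa\hh-\pa h|\le C\Theta^{-2}$.
\end{proof}

\begin{lemma}\label{l3.3}
If $C_*$ is large enough, then every $\ga\in[1/L,1]$ is good.
\end{lemma}
\begin{proof}
The value $\ga=1$ is good. By \eqref{mono}, it suffices to show that if $\ga$ is good, then \eqref{good} holds with $4\nn_0$ in place of $8\nn_0$. By \eqref{cov} we may assume $|\re z|\le D$.

Let $f$ be nonrandom and supported in some $U$, with $\|f\|=1$. Its coefficients in the orthonormal Fourier basis are at most $L^{-D/2}$. Lemma \ref{l3.2} shows that $|g|\le C(|\hh|+\ga)^{-1}$ and that Lemma \ref{l2.3}(i) applies. Summing over dyadic values of $|\hh|$, we find
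\begin{equation}\label{log}
\|\E G^*f\|^2\le C+CL^{-D}\sum_{|\hh(z+k)|\le c_2}\big(|\hh(z+k)|+\ga\big)^{-2}\le C\Theta .
\end{equation}
Since $\|G^*f\|\le\nb$, \eqref{ES} and \eqref{l31b} give $\E\|G^*f\|\le C\Theta^{1/2}+C\delta\nn_0^2\le C\Theta^{1/2}$. Next apply \eqref{PMT} to the scalar $\|G^*f\|$. The $L^{2q}(\PP)$ norm of its deviation from the mean is at most $C\sqrt q\,\delta\nn_0^2\le CC_*^2/\Theta$. By Markov's inequality,
\begin{equation}\label{onef}
\PP\big(\|G^*f\|>C\Theta^{1/2}\big)\le e^{-2q}.
\end{equation}

Let $G^0$ be the inverse of the constant matrix $\left(\begin{smallmatrix}-i\ga&1\\1&-i\ga\end{smallmatrix}\right)$, and let $\mc C(f_1,f_2)=\Lambda(Bf_2,B^*f_1)$. Then $|G^0|\le1$ and
\begin{equation}\label{G0}
G=G^0+G^0\mc CG .
\end{equation}
By Lemma \ref{l2.1}(ii), with a suitable fixed $\eta$,
$$\nn\le\max_U\|\Pi_U1_UG\|+1+\tfrac12\nn .$$
Apply \eqref{onef} to orthonormal bases of the ranges of the $\Pi_U$, which contain at most $CL^D$ functions in all. We conclude that $\PP(\nn\le C\Theta^{1/2})\ge1/2$. We take $C_*$ to be this constant $C$.

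Now let $Z=-1/\nn$. By \eqref{l31a}, inequality \eqref{BLM} applies with $v=C\delta^2$. Since $\PP(Z\le-1/\nn_0)\ge1/2$, the variance bound gives $\E Z\le-1/\nn_0+C\delta\le-3/(4\nn_0)$. Hence
$$\PP(\nn>4\nn_0)\le\PP\big(Z>\E Z+1/(2\nn_0)\big)\le\exp\big(-c(\delta\nn_0)^{-2}\big)\le e^{-\Theta^4}.$$
This closes the induction.
\end{proof}

We can now locate the frequencies of all approximate solutions of $Hv=0$ at once.

\begin{lemma}\label{l3.4}
Let $z\in\mc Z$ be purely imaginary, and let $\mc Q(z)$ be the Fourier projection on $\{k:|\hh(z+k)|\ge2\ga\}$. With probability at least $1-e^{-2\Theta^2}$,
\begin{equation}\label{l34re}
\|\mc Q(z)v\|\le2\ga^{-1}\|H(z)v\|+2\Theta^{-1}\|v\|\qquad\text{for all }v\in L^2(\T).
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=\ga\im G=\ga^2(\mc H^2+\ga^2)^{-1}$. Then $Z=\Pi^LY\Pi^L$ is a Hermitian matrix of size at most $CL^{2D}$. By \eqref{l31b} and $\ga\|G\|\le1$,
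$$\sum_Q\E'(Z-Z^Q)^2\le C\delta^2\nb^2 .$$
So \eqref{PMT} gives $(\E\|Z-\E Z\|^{2q})^{1/2q}\le C\sqrt q\,\delta\nn_0\le CC_*\Theta^{-3/2}$. On the other hand, \eqref{G0}, its analogue for $G^*$, and Lemma \ref{l2.1}(iii) show that $\|(1-\Pi^L)(Y-\ga\im G^0)\|\le CL^{-1/2}$. Therefore $\|Y-\E Y\|\le1/\Theta$ with probability at least $1-e^{-2q}$.

The lower diagonal block of $Y$ is $W=\ga^2(H^*H+\ga^2)^{-1}$, and $\|(1-W)v\|\le\ga^{-1}\|Hv\|$. By \eqref{M}, the symbol of $\E W$ is $\ga\ga_1/(\ga_1\ga_2+|\hh|^2)$. This is at most $1/2$ where $|\hh|\ge2\ga$. Thus
$$\tfrac12\|\mc Q(z)v\|\le\|(1-\E W)v\|\le\ga^{-1}\|Hv\|+\Theta^{-1}\|v\| ,$$
which is \eqref{l34re}.
\end{proof}

We return to $\R^D$ and to the unscaled field $A$.

\begin{theorem}\label{t3.1}
There are $N_0=N_0(d,\mu)$ and a random variable $\mc R$, with $\PP(\mc R>R)\le Ce^{-(\log R)^2}$ for $R\ge1$, such that the following holds. Let $R\ge\mc R$ be a power of $2$, let $|\nu|=1$ and $|x_0|\le R$, and suppose that
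$$R^{-1}\le\vk\le\tau/4,\qquad\tau\le(\log R)^{-N_0},\qquad|\varsigma|,|E|\le c_0\tau^2 ,$$
where $\varsigma$ is real. Put $s=\nu\cdot(x-x_0)$ and $\rho_\pm=\exp(\tau s+\varsigma t\pm\vk|s|)$. Assume that $v,\na v,f,F$ are square integrable and supported in $B_R$, and that $\pa_tv-\dv(A\na v)=f+\dv F$. Then
\begin{equation}\label{two}
\|\rho_-v\|\le\frac C{\tau\vk}\big(\|\rho_+f\|+\tau\|\rho_+F\|\big)+\frac C{\log R}\|\rho_+v\| .
\end{equation}
In the time independent case the variable $t$ is absent and $\pa_tv$ is replaced by $Ev$.
\end{theorem}
\begin{proof}
First fix a large $R$ and the parameters $\nu,\tau,\vk,\varsigma,E$. Choose coordinates in which $\nu=e_1$, and rescale by $(x,t)\mapsto(\tau x,\tau^2t)$. This reduces \eqref{two} to the case $\tau=1$, with the coefficient $A_\ell$, where $\ell$ is the original value of $\tau$. The new value of $\vk$ lies between $(\log R)^{N_0}/R$ and $1/4$. Take $L=4R$, $N_0=4/\alpha$ and $\ga=c_2\vk/2$. Then \eqref{range} holds, and $a=A_\ell$ on the support of $v$.

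Let $z_\pm=i((1\pm\vk)e_1,\varsigma)$, and regard $v_\pm=e^{(1\pm\vk)s+\varsigma t}v$ as functions on $\T$. Since $H=BP$, \eqref{en} gives
$$\|H(z_\pm)v_\pm\|\le C\big(\|\rho_+f\|+\|\rho_+F\|\big).$$
Write $k=(k_1,k')$. By Lemma \ref{l2.3}(ii), for each $k'$ there is a sign such that $|\hh(z_\pm+k)|\ge2\ga$ for all $k_1$. This choice defines Fourier projections $\mc P_\pm$ in the variables other than $x_1$. They satisfy $\mc P_++\mc P_-=1$ and $\mc P_\pm\le\mc Q(z_\pm)$, and they commute with functions of $s$. Since $e^{-\vk|s|}\le e^{\pm\vk s}$, we get
$$\|\rho_-v\|^2=\sum_\pm\|\mc P_\pm(\rho_-v)\|^2\le\sum_\pm\|\mc P_\pm v_\pm\|^2\le\sum_\pm\|\mc Q(z_\pm)v_\pm\|^2 .$$
By Lemma \ref{l3.4}, \eqref{two} holds for all $v$ and $x_0$ outside an event of probability $2e^{-2(\log4R)^2}$.

Now take a union over an $R^{-5}$-net of admissible parameters, which has at most $R^C$ points. Passing to the nearest point of the net changes $\rho_\pm$ on $B_R$ by a bounded factor. The change of $E$ contributes at most $CR^{-3}\|\rho_+v\|$ to \eqref{two}. So \eqref{two} holds for all parameters outside an event of probability $CR^Ce^{-2(\log4R)^2}$. Summing over the powers of $2$ gives $\mc R$.
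\end{proof}

\section{Unique continuation for time dependent coefficients}
Take $N=N_0+1$ in \eqref{lam}, and set $\va_*=\min\{\va_0,\mc R^{-1/3}\}$, where $\va_0$ is a small constant. Then \eqref{tail} holds. Let $\va\le\va_*$, and apply Theorem \ref{t3.1} with $\va^{-3}\le R<2\va^{-3}$. After rescaling, \eqref{two} holds for the operator $\pa_t+\mc L_\va$, with $|\log\va|$ in place of $\log R$, whenever the supports lie in $\Om\times(0,1)$ and
\begin{equation}\label{macro}
1\le\vk\le\tau/4,\qquad\tau\le|\log\va|^{1/2}\la_\va,\qquad|\varsigma|,|E|\le c_0\tau^2 .
\end{equation}
In the time independent case the same is true for $E+\mc L_\va$ in $\Om$.

\subsection{A Carleman estimate for $\la\le\la_\va$}
Fix a ball $\om_0\Subset\om$. By \cite[Lemma 1.1]{fi}, there is $\psi\in C^2(\overline\Om)$ with $\psi>0$ in $\Om$, $\psi=0$ on $\pa\Om$, and $|\na\psi|\ge c$ in $\overline\Om\setminus\om_0$. We normalize it so that $\psi,|\na\psi|,|\na^2\psi|\le1$. Then $\psi\le\dist(\cdot,\pa\Om)\le C\psi$.

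Large constants $K\ge400$, $K_1$, $\la_0$ and $1/\va_0$ will be chosen in this order. In this subsection $C$ and $c$ do not depend on them. For $\la_0\le\la\le\la_\va$, put $\sigma=K^3/\la$, and define $\Phi$ and $r$ on $[0,1]$ by
$$\Phi(0)=0,\qquad\Phi'(0)=\la,\qquad\Phi''=K^2r^{-2},\qquad r(y)^{-2}=\Phi'(y)+400(y+\sigma)^{-2}.$$
Integrating this linear equation gives $\la\le\Phi'\le2e^{K^2}\la$. For $y\ge\sigma$ and $\la\ge K^6$ we have
\begin{equation}\label{r}
r\le y/10,\qquad r\le\la^{-1/2},\qquad\Phi'r^2\le1,\qquad\Phi'r\ge K^3/21 .
\end{equation}
On the interval $|y'-y|\le2r(y)$, the function $\log\Phi'$ varies by at most $C/K$. So $\Phi'$, $r$ and $\Phi''$ vary there by at most an absolute factor.

Let $I\subset(0,1)$ be an interval of length $T_\la=K_1/\la$ with midpoint $t_I$. We write $bI$ for the concentric interval of length $bT_\la$. With $K_0=16e^{K^2}$, set
$$\phi(x,t)=\Phi(\psi(x))+\beta(t),\qquad\beta(t)=-4K_0\la\,(t-t_I)^2/T_\la^2,\qquad\mc N(u)=\int_{\Om\times I}e^{2\phi}|u|^2 .$$
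Note that
\begin{equation}\label{beta}
|\beta'|\le4K_0\la^2/K_1,\qquad|\beta''|\le\la^3,\qquad\phi\le-4\la\ \text{ for }t\in\overline I\setminus\tfrac12I .
\end{equation}
Finally, let $\mc O=\{x\in\Om\setminus\om:\psi\ge2\sigma\}\times\frac12I$.

\begin{lemma}\label{l4.1}
Let $A$ be time dependent and $\va\le\va_*$. If $u\in L^2(I;H^1(\Om))$ solves $\pa_tu+\mc L_\va u=0$, then
\begin{equation}\label{l41re}
\int_{\mc O}e^{2\phi}|u|^2\le\frac CK\,\mc N(u).
\end{equation}
\end{lemma}
\begin{proof}
Let $X_0=(x_0,t_0)$ with $x_0\notin\om_0$, $\psi(x_0)\ge\sigma$ and $t_0\in\frac34I$. Evaluate $r$ and $\Phi'$ at $\psi(x_0)$, and set
$$\nu=\frac{\na\psi(x_0)}{|\na\psi(x_0)|},\qquad\tau=\Phi'|\na\psi(x_0)|,\qquad\vk=\frac Kr,\qquad\varsigma=\beta'(t_0).$$
By \eqref{r} and \eqref{beta}, these parameters satisfy \eqref{macro}. Define
$$\mc B=\{|x-x_0|<r,\ |t-t_0|<r/\Phi'\},\qquad\mc S=\{X\in\tfrac14\mc B:|\psi(x)-\psi(x_0)|\le1/\vk\}.$$
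Then $\mc B\subset\Om\times I$. In $\mc B$ we have $\psi(x)-\psi(x_0)=|\na\psi(x_0)|s+O(r^2)$. Taylor's formula, \eqref{r} and \eqref{beta} give
$$c\vk^2s^2-C\le\phi(X)-\phi(X_0)-\tau s-\varsigma(t-t_0)\le C\vk^2s^2+C\qquad\text{in }\mc B .$$
After multiplying $\rho_\pm$ by a common constant, we therefore have $\rho_+\le Ce^\phi$ in $\mc B$ and $\rho_-\ge ce^\phi$ in $\mc S$.

Let $v=\chi u$, where $\chi$ is a standard cut-off function, equal to $1$ on $\frac14\mc B$ and supported in $\frac12\mc B$. Then $\pa_tv+\mc L_\va v=f+\dv F$, with
$$|f|\le Cr^{-1}(\tau|u|+|\na u|),\qquad|F|\le Cr^{-1}|u| .$$
In $\mc B$ we have $|\na\phi|+1/r\le C\tau$ and $|\pa_t\phi|\le\tau^2$. So the weighted Caccioppoli inequality gives $\|e^\phi\na u\|_{L^2(\frac12\mc B)}\le C\tau\|e^\phi u\|_{L^2(\mc B)}$. By \eqref{two},
\begin{equation}\label{loc}
\|e^\phi u\|_{L^2(\mc S)}\le C\Big(\frac1{\vk r}+\frac1{|\log\va|}\Big)\|e^\phi u\|_{L^2(\mc B)}\le\frac CK\|e^\phi u\|_{L^2(\mc B)} .
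\end{equation}

Square \eqref{loc} and integrate with respect to the measure $dX_0/|\mc B|$. Since $r$ and $\Phi'$ vary slowly, for every $X$ the set $\{X_0:X\in\mc B\}$ has measure at most $C$. If $X\in\mc O$, the set $\{X_0:X\in\mc S\}$ contains all $X_0$ with
$$|x_0-x|\le cr,\qquad|\na\psi(x)\cdot(x_0-x)|\le cr/K,\qquad|t_0-t|\le cr/\Phi',$$
where $r$ and $\Phi'$ are now evaluated at $\psi(x)$. Its measure is thus at least $c/K$. Fubini's theorem gives $cK^{-1}\int_{\mc O}e^{2\phi}|u|^2\le CK^{-2}\mc N(u)$, which is \eqref{l41re}.
\end{proof}

The boundary layer is handled by an argument that uses only \eqref{cod1}.

\begin{lemma}\label{l4.2}
If $u\in L^2(I;H^1_0(\Om))$ solves $\pa_tu+\mc L_\va u=0$, then
$$\int_{\{\psi<2\sigma\}\times I}e^{2\phi}|u|^2\le Ce^{-2K^3}\mc N(u)+Ce^{-8\la}\sup_I\|u(t)\|^2 .$$
\end{lemma}
\begin{proof}
Let $\chi=1$ where $\psi\le3\sigma$ and $\chi=0$ where $\psi\ge4\sigma$, with $|\na\chi|\le C/\sigma$. Test the equation with $\chi^2u$ and apply Hardy's inequality to $\chi u$. This gives
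$$\frac d{dt}\|\chi u\|^2+c\sigma^{-2}\|\chi u\|^2\le C\sigma^{-2}\int_{\{\psi\ge3\sigma\}}|u|^2 .$$
By \eqref{beta}, $|\beta'|\le c\sigma^{-2}/4$ if $K_1$ is large. Multiply by $\sigma^2e^{2\Phi(2\sigma)+2\beta}$ and integrate over $I$. The lemma follows from \eqref{beta} and $\Phi(3\sigma)-\Phi(2\sigma)\ge\la\sigma=K^3$.
\end{proof}

\subsection{Observability with an $O(e^{-cT\la_\va^2})$ remainder}
We need an elementary iteration.

\begin{lemma}\label{l4.3}
Let $\kappa\in\{\frac12,1\}$, $C_0\ge1$, $b\ge0$ and $1\le\la_-\le\la_+\le\infty$. Let $y\ge0$ be nonincreasing on $[0,T]$, and suppose that
$$y(t+C_0\la^{-\kappa})\le e^{C_0\la}b+e^{-\la}y(t)$$
whenever $\la_-\le\la\le\la_+$ and $0\le t\le T-C_0\la^{-\kappa}$. There is $C_1=C_1(C_0)$ such that, if $\la_*:=\la_-+C_1T^{-1/\kappa}\le\la_+$, then
$$y(T)\le3e^{C_0\la_*}b+\exp(-T\la_+^{1+\kappa}/C_1)\,y(0).$$
\end{lemma}
\begin{proof}
Go backward from $T$ with the parameters $\la^{(j)}=\min\{\la_*(1+\frac1{2C_0})^j,\la_+\}$, $j\ge0$, for as long as possible. Since $C_0\la^{(j)}\le C_0\la_*+\frac12\sum_{i<j}\la^{(i)}$, the total coefficient of $b$ is at most $e^{C_0\la_*}\sum_je^{-j/2}$. If $C_1$ is large, the steps with $\la^{(j)}<\la_+$ take total time at most $T/2$. If $\la_+=\infty$, the coefficient of $y(0)$ tends to zero. Otherwise there is room for at least $T\la_+^\kappa/(4C_0)$ further steps, and each of them gains a factor $e^{-\la_+}$.
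\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{t1} and \ref{t2} in the time dependent case]
Fix $K$ so large that the coefficients of $\mc N(u)$ in Lemmas \ref{l4.1} and \ref{l4.2} are at most $1/4$. From now on $C$ may depend on $K$ and $K_1$. For a solution $u$ of \eqref{eq1} and $I\subset(0,T)$, these lemmas and \eqref{beta} give
\begin{equation}\label{glob}
\mc N(u)\le Ce^{2\Phi(1)}\|u\|^2_{L^2(\om\times I)}+Ce^{-8\la}\sup_I\|u(t)\|^2 .
\end{equation}
The function $\|u(t)\|$ is nonincreasing, and $\beta\ge-1$ on an interval $I'$ of length $c\la^{-3/2}$. Hence, for $\la_0\le\la\le\la_\va$ and $0\le t\le T-T_\la$,
\begin{equation}\label{step}
\|u(t+T_\la)\|\le e^{C\la}\|u\|_{L^2(\om\times(0,T))}+e^{-\la}\|u(t)\| .
\end{equation}
Lemma \ref{l4.3}, with $\kappa=1$ and $\la_+=\la_\va$, gives \eqref{t1re}.

Without boundary conditions we use Lemma \ref{l4.1} alone. We have $\phi\le C$ on the complement of $\mc O\cup(\om\times I)$, and $\phi\ge c\la-1$ on $\Om'\times I'$. Cover $(\frac14,\frac34)$ by $C\la^{3/2}$ intervals $I'$. We obtain
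$$\|u\|_{L^2(\Om'\times(\frac14,\frac34))}\le e^{C\la}\|u\|_{L^2(\om\times(0,1))}+Ce^{-c\la}\|u\|_{L^2(\Om\times(0,1))},\qquad\la_0\le\la\le\la_\va .$$
Optimizing in $\la$ gives \eqref{t2re1}.
\end{proof}

\section{Unique continuation for time independent coefficients}
Let $A$ be time independent. Theorem \ref{t3.1} now controls only time frequencies that are small compared with $\tau^2$. The remaining frequencies are handled by analyticity in time.

\begin{lemma}\label{l5.1}
Let $u$ solve \eqref{eq1}, let $0<2t_1\le T$, and put $b=t_1^{-1/2}\|u\|_{L^2(\om\times(t_1,2t_1))}$. There are $C$ and $\theta\in(0,1)$, depending only on $\mu$, such that for $t_1\le t\le2t_1$ and integers $0\le j\le J$,
$$\|\pa_t^ju(t)\|\le(CJ/t_1)^j\|u^0\|,\qquad\|\pa_t^ju(t)\|_{L^2(\om)}\le C(CJ/t_1)^j\,b^\theta\|u^0\|^{1-\theta}.$$
\end{lemma}
\begin{proof}
Assume $\|u^0\|=1$. The semigroup $e^{-t\mc L_\va}$ is holomorphic and contractive in a sector which depends only on $\mu$. Cauchy's inequalities give the first estimate. In particular $\|u(t)\|_{L^2(\om)}$ is $(C/t_1)$-Lipschitz on $[t_1,2t_1]$, so its maximum there is at most $Cb^{2/3}$. By the two-constants theorem, $\|u(t)\|_{L^2(\om)}\le Cb^\theta$ in a complex $ct_1$-neighborhood of this segment. Cauchy's inequalities now give the second estimate.
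\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{t1} and \ref{t2} in the time independent case]
For solutions of $\mc L_\va u=0$, the proof of Lemma \ref{l4.1} applies with $E=0$, $\beta=0$ and the time variable deleted. Then \eqref{t2re2} follows in the same way as \eqref{t2re1}.

Let $u$ solve \eqref{eq1}, and take $I=(T_\la,2T_\la)\subset(0,T)$. In the proof of Lemma \ref{l4.1}, take the Fourier transform in time of $e^{\varsigma t}v$. At the frequency $\varpi$ it solves an elliptic equation with $E=i\varpi-\varsigma$. For $|\varpi|\le c_0\tau^2/2$ we apply \eqref{two}. By Plancherel's theorem, the other frequencies contribute at most $C\tau^{-2}\|\rho_-(\pa_t+\varsigma)v\|$ to $\|\rho_-v\|$. If $K_1$ is large, then $|\varsigma|+|\pa_t\chi|\le C\tau^2/K$ by \eqref{r} and \eqref{beta}. So \eqref{loc} holds with the additional term $C\la^{-2}\|e^\phi\pa_tu\|_{L^2(\mc B)}$, and with $C$ still independent of $K$ and $K_1$. In place of \eqref{glob} we obtain
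\begin{equation}\label{glob2}
\mc N(u)\le Ce^{2\Phi(1)}\|u\|^2_{L^2(\om\times I)}+Ce^{-8\la}\sup_I\|u(t)\|^2+C_2\la^{-4}\mc N(\pa_tu),
\end{equation}
where $C_2$ does not depend on $K_1$.

Each $\pa_t^ju$ is again a solution on $I$, so we may iterate \eqref{glob2} $J=\lceil2K_0\la\rceil$ times. We bound the resulting terms by Lemma \ref{l5.1} with $t_1=T_\la$. Choose $K_1$ so large that $C_2\la^{-4}(CJ/T_\la)^2\le1/e$, where $C$ is the constant of that lemma. Since $2\Phi(1)-J\le-8\la$, we get
$$\mc N(u)\le Ce^{2\Phi(1)}b^{2\theta}\|u^0\|^{2-2\theta}+Ce^{-8\la}\|u^0\|^2 .$$
By Young's inequality and invariance under time translations, \eqref{step} holds with $2T_\la$ in place of $T_\la$. Lemma \ref{l4.3} gives \eqref{t1re}.
\end{proof}

\begin{remark}\label{r1}
For $d\ge3$, Filonov \cite{fil} constructed a bounded uniformly elliptic matrix $A_1$, a number $\Lambda_1>0$ and a compactly supported $w\neq0$ with $-\dv(A_1\na w)=\Lambda_1w$. After scaling, $w$ is supported in $B_{1/4}$. Put $A(y)=A_1(y-p)$ if $p$ is the only Poisson point in $B_1(y)$, and $A(y)=I$ if there is no such $p$. If $\overline\om\ne\overline\Om$, then with probability tending to one $\mc L_\va$ has an eigenfunction that vanishes on $\om$ and has eigenvalue $\Lambda_1\va^{-2}$. So the remainder in \eqref{t1re} cannot be smaller than $e^{-\Lambda_1T/\va^2}$.
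\end{remark}

\begin{remark}
Let $w$ be a Dirichlet eigenfunction of $\mc L_\va$ with eigenvalue $1\le E\le c\la_\va^2$, and let $\va\le\va_*$. Taking $T=E^{-1/2}$ in \eqref{t1re} gives $\|w\|_{L^2(\Om)}\le e^{C\sqrt E}\|w\|_{L^2(\om)}$. This is the same bound as for the Laplacian.
\end{remark}

\begin{proof}[\bf Proof of Theorem \ref{t3}]
As in \cite{lz}, we combine the uniform estimate with a crude one, namely
\begin{equation}\label{crude}
\|u(T)\|\le\exp\big(C(T^{-2}+\va^{-4/3})\big)\|u\|_{L^2(\om\times(0,T))},\qquad0<\va\le1 .
\end{equation}
To prove it we use the Carleman estimate for the Dirichlet Laplacian \cite{fi}. It states that there are $\varphi\in C^2(\overline\Om)$ and $C$ such that, for $s\ge C$ and $w\in H^2(\Om)\cap H^1_0(\Om)$,
$$\|e^{s\varphi}w\|\le Cs^{-3/2}\|e^{s\varphi}\Delta w\|+C\|e^{s\varphi}w\|_{L^2(\om)} .$$
Let $t_1=K_2\la^{-1/2}\le T/2$, $J=\lceil3\la\rceil$ and $w_j=\mathsf a(x/\va)^{1/2}\pa_t^ju(2t_1)$. The equation gives $|\Delta w_j|\le C\va^{-2}|w_j|+C|w_{j+1}|$. Take $s^{3/2}=K_3(\va^{-2}+J/t_1)$, with $K_3$ a large constant. Then
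$$\|e^{s\varphi}w_j\|\le C\|e^{s\varphi}w_j\|_{L^2(\om)}+\frac{Ct_1}{K_3J}\|e^{s\varphi}w_{j+1}\| .$$
Iterating $J$ times and using Lemma \ref{l5.1}, we find
$$\|u(2t_1)\|\le e^{Cs}\big(b^\theta\|u^0\|^{1-\theta}+e^{-J}\|u^0\|\big).$$
Here $s\le C(\va^{-4/3}+K_2^{-2/3}\la)$. So $e^{Cs}\le e^\la$ if $K_2$ is large and $\la\ge K_2\va^{-4/3}$. By Young's inequality and invariance under time translations, Lemma \ref{l4.3} applies with $\kappa=1/2$, $\la_-=K_2\va^{-4/3}$ and $\la_+=\infty$. This proves \eqref{crude}.

Apply \eqref{t1re} on $(T/2,T)$ and \eqref{crude} on $(0,T/2)$. For small $\va\le\va_*$ we obtain
$$\|u(T)\|\le\Big(e^{2C/T}+\exp\big(C(T^{-2}+\va^{-4/3})-cT\la_\va^2/2\big)\Big)\|u\|_{L^2(\om\times(0,T))} .$$
Since $\va^{4/3}\la_\va^2\to\infty$, this gives \eqref{t3re}. For $\va\ge\min\{\va_*,\va_T\}$, estimate \eqref{crude} provides a finite random bound. The statement on null controllability follows by duality.
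\end{proof}

\end{document}
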